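\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cl}[1]{\mathcal{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fi}{{\rm F}}
\newcommand{\id}{{\rm id}}
\newcommand{\Cb}{\overline{C}_{0EF}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Zero-error capacity with feedback]
{Convex corners and the zero-error capacity of quantum channels with feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a single-letter formula for the zero-error classical capacity of an arbitrary finite dimensional quantum channel assisted by noiseless quantum feedback. This extends Shannon's feedback theorem of 1956 to all quantum channels and solves a problem of Duan, Severini and Winter. The formula is an optimisation over a one-parameter family of non-commutative convex corners. It shows that the capacity is computable, that its activated version dominates the no-signalling assisted zero-error capacity and that, unlike its classical counterpart, it is not additive.
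\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shannon \cite{Sh} founded zero-error information theory with two problems. The first, to find the capacity of a graph, is still open. The second he solved: with noiseless feedback, the zero-error capacity of a channel is either zero or the logarithm of a fractional packing number. This theorem is a principal reason why fractional graph parameters, and the convex corners over which they are optimised, matter in information theory.

For a quantum channel, the confusability graph is replaced by an operator system \cite{DSW13}. Boreland, Todorov and Winter \cite{BTW} developed the matching theory of convex corners in matrix algebras. They proved a second anti-blocker theorem, studied tensor products, and defined quantum fractional parameters. It is natural to ask which such parameter is a capacity, as in Shannon's theorem. The operational problem was posed by Duan, Severini and Winter \cite{DSW16}. They showed that the zero-error capacity with quantum feedback depends only on the span $\cl K$ of the Kraus operators, decided when it is positive, bounded it by the least entanglement-assisted capacity compatible with $\cl K$, and evaluated it for Weyl diagonal channels. The general case was left open.

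In this paper we determine the capacity of every channel. In its activated form, it is
\begin{equation}\label{eq_main}
\Cb(\cl K)=\min_{0\le\lambda\le1}\ \min_{\Psi}\
\frac{\tilde I_{1/2}(\Psi)+\lambda\,\tilde I_{1/(1-\lambda)}(\Psi)}{1+\lambda}
\end{equation}
(Theorem \ref{th_main}). Here $\tilde I_\alpha$ is the sandwiched R\'enyi mutual information, and $\Psi$ ranges over all non-zero completely positive maps with Kraus operators in $\cl K$. Trace preservation is not imposed, because a zero-error code survives any postselection on the environment. Both this freedom and the parameter $\lambda$ are needed already for amplitude damping.

The upper bound adapts the comparison with replacer channels of Cooney, Mosonyi and Wilde \cite{CMW}, which builds on \cite{DJKR, GW}; additivity for R\'enyi orders below one is treated in \cite{LX}. The endpoint $\lambda=1$ corresponds to the semidefinite bound of Li and Li \cite{LL} for no-signalling assistance. Families of convex sets that are closed under tensor products together with their polars were exploited in \cite{FFF}.

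Most of the work lies in the lower bound. We keep the branches of a protocol in superposition, and use those in which the receiver is ahead to cancel, exactly, the errors in those in which he is behind. For this, the former must dominate the latter as operators on the environment. We call a protocol that produces such domination an \emph{amplifier}, and show that every amplifier can be used to build a more efficient one. Our bookkeeping is reminiscent of the point games of Kitaev and Mochon \cite{Mo}, and the adaptive choice of $\lambda$ follows the idea of Blackwell's approachability theorem \cite{Bl}.

Section \ref{s_corners} introduces the convex corners and identifies their anti-blockers. Section \ref{s_upper} contains the upper bound. In Section \ref{s_prot} we construct the elementary protocols, and in Section \ref{s_amp} the amplifiers. Section \ref{s_main} completes the proof of \eqref{eq_main}, and Section \ref{s_ex} gives two examples which together violate additivity.

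\subsection{Notation}

Hilbert spaces are finite dimensional, logarithms are binary, $\|\cdot\|_p$ is the Schatten norm, and identity tensor factors are omitted. The fidelity of positive operators is $\Fi(X,Y)=\|X^{1/2}Y^{1/2}\|_1^2$. It is monotone in each variable, does not decrease under channels, and satisfies $\Fi(S^*XS,Y)=\Fi(X,SYS^*)$ and
\begin{equation}\label{eq_alb}
2\sqrt{\Fi(X,Y)}=\inf_{Z>0}\left(\Tr XZ+\Tr YZ^{-1}\right);
\end{equation}
see \cite{Wa}. In particular, $\sqrt{\Fi}$ is jointly concave.

A \emph{convex corner} is a non-empty closed convex set $\cl A$ of positive operators such that $0\le X\le Y\in\cl A$ implies $X\in\cl A$. The \emph{anti-blocker} of a set $\cl G$ of positive operators is
$\cl G^\sharp=\{Z\ge0:\Tr ZX\le1 \mbox{ for all } X\in\cl G\}$.
We use the second anti-blocker theorem \cite[Sections 3 and 4]{BTW} in the following form: if $\cl G$ is non-empty, compact and convex, then $\cl G^{\sharp\sharp}$ consists of the positive operators dominated by an element of $\cl G$.

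We fix a channel $\Phi:\cl L(A)\to\cl L(B)$ with Stinespring isometry $V:A\to B\otimes E$ and Kraus space $\cl K$. Let $R$ be a copy of $A$ and $\Omega=\sum_ie_i\otimes e_i\in R\otimes A$. The Choi operator of a map $\Psi$ is $(\id\otimes\Psi)(\Omega\Omega^*)$. Let $P$ be the projection onto $(I\otimes\cl K)\Omega\subseteq R\otimes B$. The completely positive maps with Kraus operators in $\cl K$ then correspond to the cone
$\cl J=\{J\ge0:J=PJP\}$.

\section{A scale of convex corners}\label{s_corners}

In this section, we define the right hand side of \eqref{eq_main} and derive a dual expression for it. Let $\lambda\in[0,1]$, $p=1/(1-\lambda)$ and $q=1/\lambda$. Below, $\tau$ and $\sigma$ range over the states on $R$ and $B$, while $X$ and $Y$ range over the strictly positive operators on $R$ and $B$ with $\|X\|_p\le1$ and $\|Y\|_q\le1$.

\begin{definition}
For a positive operator $J$ on $R\otimes B$, set
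$$\mu(J)=\min_\tau\max_\sigma\Fi(J,\tau^2\otimes\sigma),\qquad
\nu_\lambda(J;Y)=\sup_X\left\|J^{1/2}(X\otimes Y^{-1})J^{1/2}\right\|_p,$$
and $\nu_\lambda(J)=\inf_Y\nu_\lambda(J;Y)$. Let
$$C_\lambda(\cl K)=\frac1{1+\lambda}\ \min_{0\ne J\in\cl J}\ \log\frac{\nu_\lambda(J)}{\mu(J)}.$$
\end{definition}

It suffices to consider $X=\tau^{1-\lambda}$ and $Y=\sigma^\lambda$. Thus, if $J$ is the Choi operator of a channel $\Psi$, then $-\log\mu(J)=\tilde I_{1/2}(\Psi)$ and $\log\nu_\lambda(J)=\lambda\tilde I_p(\Psi)$. For general $\Psi$, these identities define the terms in \eqref{eq_main}. Note that $\nu_0(J)=\|\Tr_BJ\|$. Comparing Schatten norms, we see that $\log\nu_\lambda(J)$, and hence $(1+\lambda)C_\lambda(\cl K)$, is Lipschitz in $\lambda$ with constant $2\log\dim(R\otimes B)$.

The function $\sqrt{\Fi(J,\tau^2\otimes\sigma)}=\|J^{1/2}(\tau\otimes\sigma^{1/2})\|_1$ is convex in $\tau$ and jointly concave in $(J,\sigma)$. The norm defining $\nu_\lambda$ is convex in $Y$, and Epstein's theorem \cite{Ep} states that
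\begin{equation}\label{eq_eps}
\tau\mapsto\Tr(S^*\tau^{1/p}S)^p\ \mbox{ is concave for every $S$ and } 1\le p<\infty.
\end{equation}
By Sion's minimax theorem, the two optimisations may therefore be interchanged, both in $\mu$ and in $\nu_\lambda$.

The second inequality of the next lemma is known \cite{DJKR, CMW}; the same short argument gives both.

\begin{lemma}\label{l_chain}
Let $\Psi$ be completely positive with Choi operator $J$, and let $\sigma$ satisfy $\min_\tau\Fi(J,\tau^2\otimes\sigma)=\mu(J)$. Let $W\ge0$ act on $D\otimes A$, let $\zeta\ge0$ act on $D$, and set $W'=(\id\otimes\Psi)(W)$. Then
$$\Fi(W',\zeta\otimes\sigma)\ge\mu(J)\,\Fi(\Tr_AW,\zeta),\qquad
\|Y^{-1/2}W'Y^{-1/2}\|_p\le\nu_\lambda(J;Y)\,\|\Tr_AW\|_p.$$
Consequently, $\mu$ is supermultiplicative and $\nu_\lambda$ is submultiplicative under tensor products.
\end{lemma}

\begin{proof}
Decomposing $W$ into rank one operators, write $W=S^*(\Omega\Omega^*\otimes I_H)S$ with $S:D\to R\otimes H$. Then $S^*S=\Tr_AW$ and $W'=S^*(J\otimes I_H)S$. The operator $T=(S\zeta S^*)^{1/2}$ has trace $\sqrt{\Fi(\Tr_AW,\zeta)}$, and
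$$\Fi(W',\zeta\otimes\sigma)=\|J^{1/2}(T\otimes\sigma^{1/2})\|_1^2
\ge\|J^{1/2}(\Tr_HT\otimes\sigma^{1/2})\|_1^2\ge\mu(J)(\Tr T)^2.$$

For the second inequality, assume that $\|\Tr_AW\|_p=1$. Its left hand side equals $\|J^{1/2}(SS^*\otimes Y^{-1})J^{1/2}\|_p$, which settles the case $p=\infty$. Otherwise $SS^*=\theta^{1/p}$ for a state $\theta$ on $R\otimes H$. By \eqref{eq_eps}, the norm does not decrease when $\theta$ is averaged over the unitaries of $H$. For $\theta=\tau\otimes I/\dim H$, it is at most $\nu_\lambda(J;Y)$.

For the last claim, apply each inequality twice, to $W=\tau^{1/2}\Omega\Omega^*\tau^{1/2}$ with $\zeta=\tau$, and to $W=X^{1/2}\Omega\Omega^*X^{1/2}$, respectively.
\end{proof}

Exchanging the roles of $R$ and $B$, and of $\lambda$ and $1-\lambda$, set
$$\nu'_\lambda(Z)=\inf_X\sup_Y\|Z^{1/2}(X^{-1}\otimes Y)Z^{1/2}\|_q.$$
This parameter is also submultiplicative. Let
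$$\cl A_\lambda=\{J\ge0:\nu_\lambda(J)\le1\},\qquad \cl B_\lambda=\{Z\ge0:\nu'_\lambda(Z)\le1\}.$$

\begin{lemma}\label{l_corner}
The sets $\cl A_\lambda$ and $\cl B_\lambda$ are bounded convex corners with non-empty interior, and each is the anti-blocker of the other.
\end{lemma}

\begin{proof}
Let $\cl C=\{J\ge0:\inf_Y\|Y^{-1/2}JY^{-1/2}\|_p\le1\}$. For $0<\lambda<1$, this set is convex because $\Tr(\sigma^{-\lambda/2}J\sigma^{-\lambda/2})^p$ is jointly convex in $(J,\sigma)$ \cite{FL}; at the endpoints, convexity is clear. The defining functional is thus sublinear, as well as finite and monotone, and hence continuous. So $\cl C$ is a convex corner and, by the duality of Schatten norms,
$\cl C^\sharp=\{Z\ge0:\sup_Y\|Y^{1/2}ZY^{1/2}\|_q\le1\}$.

By the minimax property, $J\in\cl A_\lambda$ if and only if $X^{1/2}JX^{1/2}\in\cl C$ for all $X$. Hence $\cl A_\lambda$ is a convex corner. It is bounded and has interior, since $\nu_\lambda$ is comparable to $\nu_0$. By symmetry, the same holds for $\cl B_\lambda$.

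H\"older's inequality gives $\Tr JZ\le\nu_\lambda(J)\nu'_\lambda(Z)$, so $\cl A_\lambda\subseteq\cl B_\lambda^\sharp$. Conversely, let $J\in\cl B_\lambda^\sharp$. Since $X^{1/2}\cl C^\sharp X^{1/2}\subseteq\cl B_\lambda$, we have $X^{1/2}JX^{1/2}\in\cl C^{\sharp\sharp}=\cl C$ for all $X$. Thus $\cl A_\lambda=\cl B_\lambda^\sharp$, and $\cl A_\lambda^\sharp=\cl B_\lambda^{\sharp\sharp}=\cl B_\lambda$.
\end{proof}

A \emph{witness} is a pair $(\tau,Z)$, where $Z\in\cl B_\lambda$ and $PZP$ is invertible on $\ran P$. Its \emph{value} is $\beta=\|\Tr_R(\tau(PZP)^{-1}\tau)\|$. Tensor products of witnesses are witnesses, and their values multiply. By \eqref{eq_alb}, applied on $\ran P$, and Lemma \ref{l_corner},
\begin{equation}\label{eq_wit}
\Fi(J,\tau^2\otimes\sigma)\le\Tr(JZ)\,\Tr\left((\tau^2\otimes\sigma)(PZP)^{-1}\right)\le\beta\,\nu_\lambda(J),\qquad J\in\cl J.
\end{equation}

\begin{prop}\label{p_dual}
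The infimum of the values of all witnesses is $2^{-(1+\lambda)C_\lambda(\cl K)}$. Moreover,
$C_\lambda(\cl K_1\otimes\cl K_2)=C_\lambda(\cl K_1)+C_\lambda(\cl K_2)$.
\end{prop}

\begin{proof}
Let $\beta_0=2^{-(1+\lambda)C_\lambda(\cl K)}$, which is the maximum of $\mu$ on $\cl G=\cl A_\lambda\cap\cl J$. By \eqref{eq_wit}, every value is at least $\beta_0$. By the minimax theorem, there exists $\tau$ with $\Fi(J,\tau^2\otimes\sigma)\le\beta_0$ for all $J\in\cl G$ and all $\sigma$. Let $\beta>\beta_0$. By \eqref{eq_alb} and the minimax theorem again, there exists $Z_0>0$ on $\ran P$ with
$$\max_{J\in\cl G}\Tr JZ_0+\|\Tr_R(\tau Z_0^{-1}\tau)\|\le2\sqrt\beta.$$
After rescaling $Z_0$, the first term equals $1$ and the second is at most $\beta$. In $\cl L(\ran P)$ we have $\cl G=(P\cl B_\lambda P)^\sharp$, and so $Z_0\in(P\cl B_\lambda P)^{\sharp\sharp}$. Hence $Z_0\le PZP$ for some $Z\in\cl B_\lambda$, and $(\tau,Z)$ has value at most $\beta$.

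Tensoring witnesses shows that $C_\lambda$ is superadditive, and Lemma \ref{l_chain} shows that it is subadditive.
\end{proof}

\section{The upper bound}\label{s_upper}

We recall the model of \cite{DSW16}. In a \emph{feedback code}, Alice uses $\Phi$ $N$ times and a noiseless classical bit channel $b$ times, in any prescribed order. Before each transmission, Bob may send her an arbitrary quantum system, and both may act locally. At the end, Bob must identify with certainty which of $M$ messages Alice holds. The \emph{activated capacity} $\Cb(\cl K)$ is the supremum of $(\log M-b)/N$ over all such codes, and $C_{0EF}(\cl K)$ is the supremum over those with $b=0$.

\begin{prop}\label{p_upper}
We have $\Cb(\cl K)\le C_\lambda(\cl K)$ for every $\lambda\in[0,1]$.
\end{prop}

\begin{proof}
Fix a code, and let $(\Pi_m)_{m=1}^M$ be the mutually orthogonal support projections of Bob's final states. Let $\Psi$ have Choi operator $J\in\cl J$, choose $\sigma$ as in Lemma \ref{l_chain}, and let $\sigma'$ be an invertible state. Let $\rho_m$ be Bob's unnormalised state when the code is run with $\Psi$ in place of $\Phi$. Let $\zeta$ (resp. $\zeta'$) be his state when every output of $\Phi$ is replaced by $\sigma$ (resp. $\sigma'$), and every noiseless bit by $I/2$. These two states do not depend on $m$, and $\rho_m$ is supported within the support of $\zeta'$.

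Follow the quantities $\Fi(\rho_m,\zeta)$ and $\|\zeta'^{-\lambda/2}\rho_m\zeta'^{-\lambda/2}\|_p$ through the protocol. Both start at $1$, and Alice's local operations do not affect them. By data processing \cite{FL}, Bob's operations neither decrease the first nor increase the second. Lemma \ref{l_chain} controls each transmission; for a noiseless bit, the two factors are $1/2$ and $2^\lambda$. At the end, choose $m$ with $\Tr\Pi_m(\zeta+\zeta')\le2/M$. Since $\Psi$ is dominated by a multiple of $\Phi$, we have $\rho_m=\Pi_m\rho_m\Pi_m$. Measuring $\Pi_m$, we obtain
$$2^{-b}\mu(J)^N\le(2/M)\Tr\rho_m,\qquad (M/2)^\lambda\Tr\rho_m\le2^{\lambda b}\nu_\lambda(J;\sigma'^\lambda)^N.$$
Eliminating $\Tr\rho_m$ and optimising gives $\log M-b\le NC_\lambda(\cl K)+1$. Applying this to many repetitions of the code removes the last term.
\end{proof}

\section{Exact coherent protocols}\label{s_prot}

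In this section and the next, we fix $r\ge0$ and $\delta>0$ with
$r+4\delta<\min_\lambda C_\lambda(\cl K)$.
Alice may send noiseless \emph{forward qubits} at a price of two bits each, by teleportation. We write $X\lesssim Y$ if $X\le{\rm poly}(n)\,Y$.

\subsection{Configurations}

We begin with an equality test that leaves nothing behind. Erasing by running a protocol backwards goes back to \cite{CDNT}; here we also exchange the parties.

\begin{lemma}\label{l_eq}
Suppose that Alice knows $u\in\{0,1\}^k$ and Bob has a register with basis $(e_v)_{v\in\{0,1\}^k}$. With feedback and $O(\sqrt k)$ forward qubits, they can apply $I-2e_ue_u^*$ to this register exactly, with no other effect.
\end{lemma}

\begin{proof}
Cut $u$ and $v$ into $g=\lceil\sqrt k\rceil$ pieces of at most $g$ bits. In round $t$, provided no mismatch has been found, Bob sends a copy of his $t$-th piece. Alice compares it with hers and sends a copy of the one-bit result. She erases the piece if it matches, and otherwise moves it to a $g$-qubit buffer. After a mismatch, only blanks are exchanged. Finally, she returns the buffer and Bob erases it.

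This reversible protocol uses $2g$ forward qubits. Its only effect is that both parties hold the position of the first mismatch, if there is one, so Bob can apply the required sign. The protocol with the parties exchanged has the same effect, and sends $2g$ qubits from Bob to Alice. Its inverse therefore erases both records using $2g$ forward qubits.
\end{proof}

Let Alice's message be a long binary string $m_1m_2\dots$. The parties keep a public integer $\kappa$, the \emph{cost}. It is raised by $2$ for each forward qubit and by $\lceil rn\rceil$ for each block of $n$ uses of $\Phi$, and it may also be raised at will.

\begin{definition}
A \emph{configuration} is a Laurent polynomial $x=\sum_jx_jz^j$ whose coefficients are positive operators on a space $H$. The exponents that occur are its \emph{levels}. The parties \emph{hold} $x$ if $H$ is the environment of the channel uses so far and, given the public measurement outcomes, the unnormalised global vector is
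$$\sum_je_j\otimes\left(e_j\otimes e_{m_1\dots m_{\kappa+j}}\right)\otimes\xi_j.$$
Here Alice has the first factor, Bob has the second, and $\xi_j$ is a purification of $x_j$, independent of the message, whose purifying system is Bob's.
\end{definition}

Thus the level counts the bits delivered in excess of the cost, and raising $\kappa$ by one multiplies $x$ by $z^{-1}$. The parties start by sending some bits through dense coding, after which they hold the configuration $1$. Our protocols are finite, so enough bits can be sent to ensure that $\kappa+j$ is never negative.

\begin{lemma}\label{l_rules}
Suppose that the parties hold $x$. In what follows, $x^w$ and $x^a$ denote configurations.
\begin{itemize}
\item[(S)] If $x=\sum_wx^w$, they can produce a public outcome $w$ and then hold $x^w$.
\item[(L)] Suppose that $x=\sum_ax^ag_a$, where each $g_a\to g'_a$ is one of the substitutions
\begin{align*}
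1&\to z^{-s}&&\mbox{(forgetting)},\\
1&\to2^{-s}z^s+1-2^{-s}&&\mbox{(guessing)},\\
z^{-s}+2^s&\to1+2^s&&\mbox{(absorbing)},
\end{align*}
with $0\le s\le S$. Then they can pass to $z^{-O(\sqrt S)}\sum_ax^ag'_a$.
\end{itemize}
\end{lemma}

\begin{proof}
(S) Controlled on $j$, Bob converts $\xi_j$ into $\sum_we_w\otimes\xi_j^w$, where $\xi_j^w$ purifies $x^w_j$. He measures $w$ and announces it.

(L) We may assume that there are $O(S)$ labels $a$. Bob creates the label as above and, without measuring it, sends Alice a copy. They run the protocols below controlled on $a$ and on the level, padded with blanks to a common schedule. Alice then updates her level and returns her labels, using $O(\log S)$ qubits. These become part of Bob's purifying system.

To forget, Bob sends his last $s$ bits to Alice, who erases them. In the other two cases, let $u$ be the $s$ bits in question, $M=2^s$ and $\eta=M^{-1/2}\sum_ve_v$. If $s\le1$, Alice can simply send $u$ by dense coding, so let $s\ge2$.

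To guess, apply Lemma \ref{l_eq} to $\eta$. The resulting unit vectors $\eta-2M^{-1/2}e_u$ have pairwise inner products $1-4/M$. Bob can hence map them isometrically to $\sqrt{4/M}\,e_u+\sqrt{1-4/M}\,e_\perp$, where $e_\perp$ is a new basis vector, and give Alice a flag distinguishing the two terms. It suffices to do this on a quarter of $x^a$.

To absorb, let $\gamma=8(M-2)/M^2\in[1/M,1]$. It suffices to implement $\gamma z^{-s}+1-\gamma\to1$. Bob uses the same purification for both terms. Alice, told which term she is in, resets her level to the upper one and returns that flag. Bob now has $\sqrt\gamma\,e_\perp+\sqrt{1-\gamma}\,e_u$. These vectors have pairwise inner products $\gamma$, as do the unit vectors $(1-\frac2M)e_u+\frac2M\sum_{v\ne u}e_v$, so he can convert the former into the latter. Lemma \ref{l_eq} turns these into the orthonormal vectors $2M^{-1/2}\eta-e_u$, which he maps to $e_u$.
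\end{proof}

\subsection{Using the channel}

Call an operator on $H^{\otimes n}$ \emph{invariant} if it commutes with the permutations. We use Hayashi's universal state $\omega_H$ \cite{Ha}, the uniform mixture of the normalised Schur--Weyl projections. It is invariant, commutes with all invariant operators, has polynomially many eigenvalues, and satisfies
\begin{equation}\label{eq_univ}
X\lesssim(\Tr X)\,\omega_H\quad\mbox{for every invariant } X\ge0.
\end{equation}

Let $Q$ be an invariant projection of rank $d\ge1$ on $R^{\otimes n}$, and set $\psi_Q=d^{-1/2}(Q\otimes V^{\otimes n})\Omega^{\otimes n}$. For a pair $h=(h_1,h_2)$ of eigenvalues of $\omega_B$ and $\omega_{R\otimes B}$, let $\Pi_h$ be the product of $Q$ and the two corresponding spectral projections; the three factors commute. Set
$$i_h=\log(dh_2/h_1),\quad Y_{Q,h}=\Tr_{RB}(\Pi_h\psi_Q\psi_Q^*),\quad
y_Q=\sum_hY_{Q,h}\,z^{\lfloor i_h-(r+3\delta)n\rfloor}.$$
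By \eqref{eq_univ}, $|i_h|=O(n)$.

\begin{lemma}\label{l_play}
The following holds for all large $n$.
\begin{itemize}
\item[(P)] If the parties hold $x=\sum_Qx^Q$, a sum over polynomially many $Q$, then they can pass to $\sum_Qx^Q\otimes y_Q$.
\end{itemize}
\end{lemma}

\begin{proof}
The label $Q$ is handled as in (L), so we fix it. Let $s=2\lceil\delta n/2\rceil$, and let $k=O(n)$ be a positive multiple of $s$, independent of $Q$, that exceeds every $i_h$. For $j=s,2s,\dots,k$, let $\Pi^j$ be the sum of the $\Pi_h$ with $j+s\le i_h<j+2s$. Let $\Pi^0$ be the sum of the remaining $\Pi_h$.

Let $U$ be a Haar random unitary on $\ran Q$. Since $\Tr\Pi_h\le1/h_2$, \eqref{eq_univ} gives
$$\mathbb E\,U\Pi_hU^*=(Q/d)\otimes\Tr_R\Pi_h\lesssim2^{-i_h}I.$$
Choose independent copies $U_v$, $v\in\{0,1\}^k$. For $j>0$, consider the sum $\Sigma$ of the projections $\Pi_v^j=U_v\Pi^jU_v^*$ over the $2^j$ strings $v$ with a given prefix of length $k-j$. Then $\|\mathbb E\Sigma\|\lesssim2^{-s}$. The matrix Chernoff bound \cite{Tr} gives
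$$\Pr(\|\Sigma\|\ge\Lambda)\le\dim(R\otimes B)^n\left({\rm e}\|\mathbb E\Sigma\|/\Lambda\right)^\Lambda.$$
There are $2^{O(n)}$ such sums. Hence, for a constant $\Lambda$, we can fix the $U_v$ so that all of them have norm at most $\Lambda$. We may assume that $\Lambda^{-1/2}=\sin\frac{\pi}{4g+2}$ for an integer $g$.

Let $u$ be the next $k$ bits of the message. Bob prepares $d^{-1/2}Q\Omega^{\otimes n}$ and sends $A^{\otimes n}$ to Alice. She applies the transpose of $U_u$ and uses the channel $n$ times, producing $U_u\psi_Q$.

Suppose that Bob knows the first $k-j$ bits of $u$. Using the corresponding sum $\Sigma$, he applies the isometry
$$W\xi=\Lambda^{-1/2}\sum_v\Pi^j_v\xi\otimes e_v+(I-\Sigma/\Lambda)^{1/2}\xi\otimes e_\perp.$$
By Lemma \ref{l_eq}, the parties can apply $(2WW^*-I)(I-2e_ue_u^*)$; they do so $g$ times, as in oblivious amplitude amplification \cite{BC}. If $\Pi_u^j\xi=\xi$, this operator rotates the plane spanned by $W\xi$ and $\xi\otimes e_u$ through $\pi/(2g+1)$, and $W\xi$ is carried to $\xi\otimes e_u$. If $\Pi_u^j\xi=0$, then $W\xi$ has no $e_u$-component and is fixed. One more use of Lemma \ref{l_eq}, with a control bit, flags the two cases for both parties. In the first case Bob has learnt $u$ and undoes $U_u$; in the second he undoes $W$.

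This test is performed for $j=k,k-s,\dots,s$ on the branch in which $u$ is still unknown. After each test, Alice sends $s$ bits by dense coding. They are the next bits of $u$ on that branch, and fresh bits of the message on the others. At the end, Bob knows $u$ on all branches and has undone $U_u$. On the branch $\Pi^j\psi_Q$ he has received $k+j$ bits, at a cost of $k+\lceil rn\rceil+O(\sqrt n)$. Since $j\ge i_h-2s$ for each $h$ contributing to $\Pi^j$, forgetting the surplus yields $y_Q$.
\end{proof}

The next lemma is the only place where the choice of $r$ is used.

\begin{lemma}\label{l_ineq}
For every $\lambda\in[0,1]$, there are convex combinations $y$ and $f$ of polynomially many $y_Q$ such that, uniformly in $\lambda$,
$$y(1/2)\lesssim2^{-\delta n}f(2^\lambda).$$
\end{lemma}

\begin{proof}
By Proposition \ref{p_dual}, there is a witness $(\tau,Z)$ of value $\beta\le2^{-(1+\lambda)(r+4\delta)}$. Let $y=y_{Q_0}$, where $Q_0$ is the most probable spectral projection of $\tau^{\otimes n}$, and let $d_0$ be its rank. Then $Q_0/d_0^2\lesssim(\tau^2)^{\otimes n}$. Let $f$ be the average of $y_Q$ over the spectral projections $Q$ of $\omega_R$.

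Let $G\ge0$ be invariant on $E^{\otimes n}$, and set $J=\Tr_E\left(G(V\Omega\Omega^*V^*)^{\otimes n}\right)$. This operator is positive, invariant and supported by $P^{\otimes n}$. For a given $Q$, put $t_h=\Tr\Pi_hJ$. Then $\Tr GY_{Q,h}=t_h/d$, and $\|\Pi_hJ\Pi_h\|\lesssim t_hh_2$ by \eqref{eq_univ}.

For $Q=Q_0$, the tensor power of the witness and \eqref{eq_wit} give
$$\beta^n\nu_\lambda(J)\gtrsim\Fi\left(J,\frac{Q_0}{d_0^2}\otimes\omega_B\right)
\ge\frac{h_1}{d_0^2}\left(\Tr(\Pi_hJ\Pi_h)^{1/2}\right)^2
\gtrsim\frac{h_1t_h}{d_0^2h_2}=2^{-i_h}\Tr GY_{Q_0,h}.$$

Next, $\nu_\lambda(J)\le\nu_\lambda(J;\omega_B^\lambda)$. By \eqref{eq_eps}, the supremum in the latter may be restricted to $X=\theta^{1-\lambda}$ with $\theta$ an invariant state. By operator monotonicity, $X\lesssim\omega_R^{1-\lambda}\le\sum_Qd^{\lambda-1}Q$, where $Q$ runs over the spectral projections of $\omega_R$. The corresponding projections $\Pi_h$ are polynomially many and sum to $I$, so $J\lesssim\sum_{Q,h}\Pi_hJ\Pi_h$. Since $\|\cdot\|_p\le\|\cdot\|_1^{1-\lambda}\|\cdot\|^\lambda$, we obtain
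$$\nu_\lambda(J)\lesssim\sum_{Q,h}d^{\lambda-1}h_1^{-\lambda}h_2^\lambda\,t_h=\sum_{Q,h}2^{\lambda i_h}\Tr GY_{Q,h}.$$
Together, the two estimates show that
$\Tr Gy(1/2)\lesssim2^{(1+\lambda)(r+3\delta)n}\beta^n\Tr Gf(2^\lambda)$.
As $y(1/2)$ and $f(2^\lambda)$ are invariant, testing against invariant $G$ suffices.
\end{proof}

\section{Amplifiers}\label{s_amp}

In this section, we argue formally with the rules (S), (L) and (P). We apply them to \emph{pairs} of configurations on the same space. The two entries may be decomposed differently, but they share the outcome in (S), the block length in (P), and the cost. A \emph{strategy} is a finite tree of such moves.

The rules are linear. Hence, if a strategy leads from $(1,1)$ to the outcomes $(y_w,f_w)$, then it also leads from $(u+v,u'+v')$ to the outcomes
\begin{equation}\label{eq_lift}
(u\otimes y_w+v\otimes f_w,\ u'\otimes y_w+v'\otimes f_w).
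\end{equation}
We say that $u,u'$ take the \emph{first role} and $v,v'$ the \emph{second role}.

We consider sequences of strategies indexed by $n$, with all estimates uniform over the outcomes. An outcome is an \emph{exit} if all levels of both entries are at least $\eta n^2$, for some $\eta>0$ independent of $n$. We say that pairs of a given form can be \emph{attained} if, for all large $n$, there is a strategy each of whose outcomes either is an exit, or has that form and has levels of absolute value $O(n)$. Common factors $z^{-O(\sqrt n)}$, and rounding, are suppressed. All starting pairs below have levels of absolute value $O(n)$, so exits remain exits under \eqref{eq_lift}. We may therefore compose a bounded number of strategies, stopping at the first exit.

\begin{lemma}\label{l_local}
There exist $\ep>0$ and an integer $c\ge\ep$ with the following property, uniformly in $\lambda,\lambda'\in[0,1]$. From $(1,1)$, one can attain pairs $(Yz^{-l},f)$ with $l\ge0$ and levels in $[-cn,cn]$, satisfying whichever of the following conditions is prescribed:
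\begin{itemize}
\item[(i)] $2^lY\lesssim2^{-\ep n}f(2^\lambda)$ and $2^{-l}Y\lesssim f(2^{\lambda'})$;
\item[(ii)] $Y\lesssim2^{-\ep n}f(2^\lambda)$ and $Y\lesssim2^{-\ep n}f(2^{\lambda'})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\ep=\delta/2$ and $\theta=1-1/n$. Take $y$ and $f$ from Lemma \ref{l_ineq}, with levels in $[-cn,cn]$. By (P), pass to $(y,\theta y+f/n)$. Let $L$ be the number of integers in $[-cn,\ep n)$. By (S), split this pair into the outcomes
$$y_jz^j(1,\theta)\quad(j\ge\ep n),\qquad \left(y_jz^j,\ \theta y_jz^j+f/(nL)\right)\quad(-cn\le j<\ep n).$$
After an outcome of the first kind, repeat the procedure; $n$ such outcomes form an exit. Otherwise we reach an outcome of the second kind, tensored with a common monomial $Wz^i$, $i\ge0$, and with its second entry multiplied by a scalar in $[\theta^n,1]$. Remove $z^i$ by raising the cost. If $j>0$, lower the terms $y_jz^j$ to level $0$ by forgetting. With $l=\max\{-j,0\}$, we have $2^ly_j\le2^{\ep n}y(1/2)$, which gives the first inequality. The second holds because the second entry contains a fixed multiple of the first.

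(ii) Apply (i) $k$ times in succession, tensoring the results. Maintain numbers $g$ and $g'$, initially zero, with $Y\lesssim2^gf(2^\lambda)$ and $Y\lesssim2^{g'}f(2^{\lambda'})$. Use (i) as stated if $g\ge g'$, and with $\lambda$ and $\lambda'$ exchanged otherwise. The larger number then falls by $l+\ep n$, while the other rises by $l$. Hence $|g-g'|\le(2c+\ep)n$ throughout, and finally $g+g'=-k\ep n$. If $k\ge3+2c/\ep$, both are at most $-\ep n$. It remains to replace $c$ by $kc$.
\end{proof}

For a configuration $y$, set
$$[y]=\sum_j2^{\max\{-j,0\}}y_j.$$
Then $[y\otimes y']\le[y]\otimes[y']$. Moreover, $[y]$ is not increased by guessing, or by lowering positive levels to non-negative ones.

\begin{definition}
Let $a,t>0$. An \emph{$(a,t)$-amplifier} is a sequence of strategies attaining, from $(1,1)$, pairs $z^{-an}(y,T)$ such that $T$ is constant in $z$ and $[y]\lesssim2^{-tn}T$.
\end{definition}

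Rescaling $n$ turns an $(a,t)$-amplifier into an $(sa,st)$-amplifier, for any $s>0$. A $(c,\ep)$-amplifier exists: apply Lemma \ref{l_local}(i) with $\lambda=0$, and lower all levels of $f$ to $-cn$. Our aim is to make $t/a$ large. We first show that an amplifier allows us to guess without failure.

\begin{lemma}\label{l_collapse}
Suppose that an $(a,t)$-amplifier exists, and let $0\le d<t/2$. Let $(u,f)$ be a pair such that the levels of $f$ are at least $-dn$ and $[u]\lesssim2^{-sn}G$, where $G=\sum_j2^{\min\{j,0\}}f_j$. Then one can attain pairs $z^{-an}(y',T')$ with $T'$ constant and $[y']\lesssim2^{-(s+t)n}T'$.
\end{lemma}

\begin{proof}
Lower the positive levels of $f$ to $0$, and guess from each negative level up to $0$. This turns $f$ into $G+v$, where $[v]\le2^{2dn}G$. Apply the amplifier with $u$ and $v$ in the first role and $G$ in the second, obtaining $z^{-an}(u\otimes y,\ G\otimes T+v\otimes y)$. For large $n$, we have $[v\otimes y]\le G\otimes T$. Hence all negative levels of $v\otimes y$ can be absorbed, and its positive levels lowered to $0$. The second entry becomes a constant $T'\ge G\otimes T$.
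\end{proof}

Let $D=c^2/\ep$ and $\varphi(j)=-Dn\log(1+2^{-j/(Dn)})$. Then $\varphi(0)=-Dn$, $\varphi(j)\le\min\{j,0\}$, $0<\varphi'<1$ and $|\varphi''|\le1/(Dn)$. In particular,
\begin{equation}\label{eq_taylor}
\varphi(j)+i\varphi'(j)\le\varphi(j+i)+\ep n/2,\qquad|i|\le cn.
\end{equation}
A pair $(gY,F)$, with $Y$ constant, will be called \emph{reduced of merit $s$} if
$$Y\lesssim2^{-sn}\sum_j2^{\varphi(j)}F_j\lesssim Y$$
and, for some $l\ge0$, one of the following holds:
\begin{itemize}
\item[(I)] $g=(2z)^{-l}$ and $F$ has at most one level;
\item[(II)] $g=(2z)^{-l}z^{cn}$ and $F$ has at most two levels.
\end{itemize}

We would like to split a pair according to the levels of its second entry. The obstacle is that an operator dominated by a sum need not be a sum of dominated operators. The next lemma overcomes it with the help of an amplifier.

\begin{lemma}\label{l_sep}
Let $t=7c$, and suppose that an $(a,t)$-amplifier exists. Let $(x,F)$ be a pair, $G_j=2^{-sn+\varphi(j)}F_j$ and $G=\sum_jG_j$. Suppose that the levels of $x$ are at least $-cn$, and that $[x]\lesssim G\lesssim2^{4cn}x(1)$. Then one can attain reduced pairs of merit $s+t$, multiplied by $z^{-an}$.
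\end{lemma}

\begin{proof}
Let $j$ range over a set of $L$ integers containing the levels of $F$, where $2\le L=O(n)$. Let $\pi$ be a polynomial in $n$ such that $[x]\le\pi G$, and such that the amplifier satisfies $[y]\le\pi2^{-tn}T$. By guessing or forgetting, move at least a fraction $2^{-2cn}$ of each coefficient of $x$ to level $cn$. Since $t>6c$, for large $n$ the first entry can now be written as
$$u+3L\pi^22^{-tn}Gz^{cn},\qquad[u]\le\pi G,$$
where $u$ is a configuration. Apply the amplifier with $u$ in the first role and everything else in the second. Set $G'_j=\pi^22^{-tn}G_j\otimes T$, $G'=\sum_jG'_j$ and $F'=F\otimes T$. Up to the factor $z^{-an}$, we obtain $(u'+3LG'z^{cn},F')$ with $[u']\le G'$.

Lower the positive levels of $u'$ to $0$. Its levels then lie in $[-l_0,0]$, where $l_0=O(n)$, and $u'_{-l}\le2^{-l}G'$. By forgetting, move $2^{-l}G'-u'_{-l}$ from level $cn$ to level $-l$, for each $l$. The first entry becomes
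$$G'\sum_{l=0}^{l_0}(2z)^{-l}+Wz^{cn},\qquad(3L-2)G'\le W\le3LG'.$$
By Douglas' factorisation lemma, $W-(3L-2)G'=\sum_{i,j}G_i'^{1/2}X_{ij}G_j'^{1/2}$ for a block matrix $X$ with $0\le X\le2I$. For $i<j$, put
$$W_{ij}=\begin{pmatrix}G_i'^{1/2}&G_j'^{1/2}\end{pmatrix}
\begin{pmatrix}\frac{3L-2+X_{ii}}{L-1}&X_{ij}\\X_{ji}&\frac{3L-2+X_{jj}}{L-1}\end{pmatrix}
\begin{pmatrix}G_i'^{1/2}\\G_j'^{1/2}\end{pmatrix}.$$
Then $W=\sum_{i<j}W_{ij}$. The middle matrix lies between $I$ and $8I$, so $G'_i+G'_j\le W_{ij}\le8(G'_i+G'_j)$. With $\theta=1/(l_0+L)$, rule (S) splits our pair into the outcomes
$$\left((2z)^{-l}G'_j,\ \theta F'_jz^j\right)\quad\mbox{and}\quad
\left(z^{cn}W_{ij},\ \theta F'_iz^i+\theta F'_jz^j\right).$$
All of them are reduced of merit $s+t$.
\end{proof}

The amplifier used in Lemma \ref{l_sep} is not wasted, since its full strength is added to the merit. This makes the following bootstrap possible.

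\begin{prop}\label{p_boot}
There exist $(a,t)$-amplifiers with $t/a$ arbitrarily large.
\end{prop}

\begin{proof}
Let $t=7c$, and fix an integer $k\ge2(D+1)/\ep$. We show that an $(a,t)$-amplifier yields a $(2ka,2kt+1)$-amplifier. This improves the ratio by a fixed factor, so the claim follows by rescaling and iterating.

We first show that, from a reduced pair $(gY,F)$ of merit $s$, one can attain reduced pairs of merit $s+\ep/2+t$, multiplied by $z^{-an}$. The factor $(2z)^{-l}$ in $g$ can be carried along unchanged, so we assume that $g=1$ in case (I) and $g=z^{cn}$ in case (II).

In case (I), apply Lemma \ref{l_local}(i), where $\lambda$ is the value of $\varphi'$ at the level of $F$. In case (II), apply Lemma \ref{l_local}(ii), where $\lambda$ and $\lambda'$ are the values of $\varphi'$ at the two levels. Give the second role to $F$ and to a fraction $\gamma=2^{-3cn}$ of $gY$. An outcome $(Y'z^{-l},f)$ produces the pair
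$$(x,F')=(Y\otimes v,\ F\otimes f),\qquad v=g\left((1-\gamma)Y'z^{-l}+\gamma f\right).$$
For each level $j$ of $F$, we have
$$[v]\lesssim2^{-\ep n}f\big(2^{\varphi'(j)}\big).$$
Indeed, $[gY'z^{-l}]$ equals $2^lY'$ in case (I) and $Y'$ in case (II), while
$\gamma[gf]\le2^{-2cn}f(1)\le2^{-cn}f(2^{\varphi'(j)})$.
Let $G=2^{-(s+\ep/2)n}\sum_j2^{\varphi(j)}F'_j$. By \eqref{eq_taylor},
$$[x]\lesssim2^{-(s+\ep)n}\sum_{i,j}2^{\varphi(j)+i\varphi'(j)}F_j\otimes f_i\le G.$$
Since $\varphi$ is $1$-Lipschitz, we also have $x(1)\ge\gamma Y\otimes f(1)\gtrsim2^{-4cn}G$. Lemma \ref{l_sep} now gives the assertion.

The pair $(1,1)$ is reduced of merit $-D$. After $k$ steps, we attain pairs $z^{-kan}(gY,F)$, where $(gY,F)$ is reduced of merit $k(t+\ep/2)-D\ge kt+1$ and the levels of $F$ are at least $-kcn$. Moreover,
$$[gY]\le Y\lesssim2^{-(kt+1)n}\sum_j2^{\min\{j,0\}}F_j.$$
As $kt>2kc$, Lemma \ref{l_collapse} applies with a $(ka,kt)$-amplifier. The result is a $(2ka,2kt+1)$-amplifier.
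\end{proof}

\section{The coding theorem}\label{s_main}

We can now establish the quantum version of Shannon's theorem.

\begin{theorem}\label{th_main}
For every quantum channel with Kraus space $\cl K$,
$$\Cb(\cl K)=\min_{0\le\lambda\le1}C_\lambda(\cl K).$$
The capacity $C_{0EF}(\cl K)$ has the same value, unless the non-commutative graph $\Span\cl K^*\cl K$ is all of $\cl L(A)$, in which case it is zero.
\end{theorem}

\begin{proof}
By Proposition \ref{p_upper}, it suffices for the first claim to show that $\Cb(\cl K)\ge r$, with $r$ as in Section \ref{s_prot}. By Proposition \ref{p_boot}, there is an $(a,t)$-amplifier with $t>4a$. Write $(0,1)=z^{2an}(0,z^{-2an})$, and apply Lemma \ref{l_collapse} with $d=2a$. In every outcome, exits included, all levels of the second entry are at least $an-O(\sqrt n)$. Fix a large $n$ for which this exceeds $r$.

By Lemmas \ref{l_rules} and \ref{l_play}, the second entries describe an actual finite protocol. Prefix it with an idle use of $\Phi$. For every public outcome $w$, it uses $\Phi$ some number $N_w\le N_0$ of times, consumes $b_w\le b_0$ noiseless bits, and delivers at least $rN_w+b_w$ message bits with certainty.

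Now fix a schedule of $N$ uses of $\Phi$, each followed by $b_0$ noiseless bits. Run the protocol repeatedly on successive portions of the message, padded with zeros if necessary. Use every spare noiseless bit to send the message from its other end. Only the last run can be incomplete, so every message of $\lfloor r(N-N_0)\rfloor+b_0(N-1)$ bits is received in full. Letting $N\to\infty$ gives $\Cb(\cl K)\ge r$.

By \cite[Proposition 2]{DSW16}, $C=C_{0EF}(\cl K)$ vanishes precisely when $\Span\cl K^*\cl K=\cl L(A)$. Suppose that $C>0$. Run $L$ copies of a feedback code in parallel, and send each batch of $L$ noiseless bits through $L/C+o(L)$ uses of $\Phi$. This shows that $C\ge\log M/(N+b/C)$, that is, $C\ge(\log M-b)/N$. Hence $C=\Cb(\cl K)$.
\end{proof}

For fixed $\lambda$, finding $C_\lambda(\cl K)$ amounts to maximising the continuous concave function $\sqrt\mu$ over the compact convex corner $\cl A_\lambda\cap\cl J$. In view of the Lipschitz dependence on $\lambda$, the capacity $\Cb(\cl K)$ can be computed from $P$ to any accuracy.

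Let $C_{0,NS}$ denote the zero-error capacity assisted by quantum no-signalling correlations \cite{DW}.

\begin{cor}\label{c_prod}
The following hold:
\begin{itemize}
\item[(i)] $\Cb(\cl K_1\otimes\cl K_2)=\min_\lambda\left(C_\lambda(\cl K_1)+C_\lambda(\cl K_2)\right)$. Thus $\Cb$ is additive on $\cl K_1$ and $\cl K_2$ if and only if they have a common minimising $\lambda$.
\item[(ii)] $C_{0,NS}(\cl K)\le\Cb(\cl K)$.
\end{itemize}
\end{cor}

\begin{proof}
(i) Combine Theorem \ref{th_main} with Proposition \ref{p_dual}.

(ii) Suppose that one assisted use of $\Phi$ carries $M$ messages. By the semidefinite programme of \cite{DW}, there are a state $\tau$ and an operator $0\le T\le I$, acting as the identity on $\ran(\tau^{1/2}P)$, such that $\Tr T(\tau\otimes\sigma)\le1/M$ for all states $\sigma$. For $J\in\cl J$, data processing under this test gives $\mu(J)\le\Tr(\tau J)/M$ and $\nu_\lambda(J)\ge M^\lambda\Tr(\tau J)$. Hence $\log M\le C_\lambda(\cl K)$, and the additivity of $C_\lambda$ completes the proof.
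\end{proof}

\section{Some examples}\label{s_ex}

In this section, we exhibit two qubit channels with no common minimising $\lambda$.

\begin{example}\label{e_ad}
Let $0<\eta<1$, and let $\cl K_1=\Span\{e_0e_0^*+\sqrt\eta\,e_1e_1^*,\ e_0e_1^*\}$ be the Kraus space of an amplitude damping channel. The range of $P$ is spanned by $k_0=e_0\otimes e_0+\sqrt\eta\,e_1\otimes e_1$ and $k_1=e_1\otimes e_0$. For $Z=e_1e_1^*\otimes I\in\cl B_0$, we have $(PZP)^{-1}=k_0k_0^*/\eta+k_1k_1^*$. Together with $\tau=\diag(\eta,1)/(1+\eta)$, this gives a witness of value $1/(1+\eta)$. Hence $C_0(\cl K_1)\ge\log(1+\eta)$.

Now let $J=k_0k_0^*+k_1k_1^*$. Taking $\sigma=e_0e_0^*$ shows that $\mu(J)\ge1$. Let $0<\lambda<1$ and $Y=(\diag(1,\eta)/(1+\eta))^\lambda$. Since $J$ commutes with $\diag(1,-1)^{\otimes2}$, \eqref{eq_eps} allows us to take $X=\tau^{1/p}$ diagonal. Thus
$$\nu_\lambda(J;Y)^p=(1+\eta)^{\lambda p}\max_\tau\left(\big(\tau_0^{1/p}+(\eta\tau_1)^{1/p}\big)^p+\tau_1\right).$$
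Choose $\theta$ with $\theta^{1-p}=1+\eta$; then $\theta\to0$ as $\lambda\to0$. By convexity, the expression being maximised is at most
$$\theta^{1-p}\tau_0+(1-\theta)^{1-p}\eta\tau_1+\tau_1\le1+\eta+o(\lambda).$$
Hence $(1+\lambda)C_\lambda(\cl K_1)\le\log(1+\eta)+o(\lambda)$, and so $\lambda=0$ is not a minimiser.

If $\Psi$ is trace preserving, the quotient in \eqref{eq_main} is at least $\tilde I_{1/2}(\Psi)\ge C_0(\cl K_1)$, because $\tilde I_\alpha$ increases with $\alpha$. Thus no trace preserving map attains the minimum for this channel.
\end{example}

\begin{example}\label{e_two}
Let $\frac12<s<1$, $\psi_\pm=\sqrt s\,e_0\pm\sqrt{1-s}\,e_1$ and $\cl K_2=\Span\{\psi_+e_0^*,\psi_-e_1^*\}$. The product unitaries $\diag(1,-1)\otimes I$ and $(e_0e_1^*+e_1e_0^*)\otimes\diag(1,-1)$ act irreducibly on $\ran P$. Since $\sqrt\mu$ is concave and $\nu_\lambda$ is convex, averaging shows that $J=P$ is optimal for every $\lambda$. This is the Choi operator of a channel.

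Taking $\sigma=e_0e_0^*$ gives $C_0(\cl K_2)=-\log\mu(P)\le-\log s$. The mutual information of the channel at the uniform input is the binary entropy $H(s)$, so $\log\nu_\lambda(P)\ge\lambda H(s)$. As $H(s)>-\log s$, the only minimiser is $\lambda=0$.
\end{example}

\begin{theorem}
Neither $\Cb$ nor $C_{0EF}$ is additive, even on channels of positive capacity.
\end{theorem}

\begin{proof}
By Corollary \ref{c_prod} and Examples \ref{e_ad} and \ref{e_two},
$$\Cb(\cl K_1\otimes\cl K_2)>\Cb(\cl K_1)+\Cb(\cl K_2).$$
A noiseless bit has $C_\lambda=1$ for all $\lambda$, by Proposition \ref{p_upper} and its proof. Tensoring each of $\cl K_1$ and $\cl K_2$ with a noiseless bit therefore preserves the strict inequality. It also makes $C_{0EF}$ positive, and hence equal to $\Cb$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} D. W. Berry, A. M. Childs, R. Cleve, R. Kothari and R. D. Somma, \emph{Exponential improvement in precision for simulating sparse Hamiltonians}, Proc. STOC 2014.

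\bibitem{Bl} D. Blackwell, \emph{An analog of the minimax theorem for vector payoffs}, Pacific J. Math. 6 (1956).

\bibitem{BTW} G. Boreland, I. G. Todorov and A. Winter, \emph{Information theoretic parameters of non-commutative graphs and convex corners}, arXiv:2103.14091.

\bibitem{CDNT} R. Cleve, W. van Dam, M. Nielsen and A. Tapp, \emph{Quantum entanglement and the communication complexity of the inner product function}, arXiv:quant-ph/9708019.

\bibitem{CMW} T. Cooney, M. Mosonyi and M. M. Wilde, \emph{Strong converse exponents for a quantum channel discrimination problem and quantum-feedback-assisted communication}, Comm. Math. Phys. 344 (2016).

\bibitem{DJKR} I. Devetak, M. Junge, C. King and M. B. Ruskai, \emph{Multiplicativity of completely bounded $p$-norms implies a new additivity result}, Comm. Math. Phys. 266 (2006).

\bibitem{DSW13} R. Duan, S. Severini and A. Winter, \emph{Zero-error communication via quantum channels, noncommutative graphs, and a quantum Lov\'asz number}, IEEE Trans. Inform. Theory 59 (2013).

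\bibitem{DSW16} R. Duan, S. Severini and A. Winter, \emph{On zero-error communication via quantum channels in the presence of noiseless feedback}, IEEE Trans. Inform. Theory 62 (2016); arXiv:1502.02987.

\bibitem{DW} R. Duan and A. Winter, \emph{No-signalling-assisted zero-error capacity of quantum channels and an information theoretic interpretation of the Lov\'asz number}, IEEE Trans. Inform. Theory 62 (2016).

\bibitem{Ep} H. Epstein, \emph{Remarks on two theorems of E. Lieb}, Comm. Math. Phys. 31 (1973).

\bibitem{FFF} K. Fang, H. Fawzi and O. Fawzi, \emph{Generalized quantum asymptotic equipartition}, arXiv:2411.04035.

\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Monotonicity of a relative R\'enyi entropy}, J. Math. Phys. 54 (2013).

\bibitem{GW} M. K. Gupta and M. M. Wilde, \emph{Multiplicativity of completely bounded $p$-norms implies a strong converse for entanglement-assisted capacity}, Comm. Math. Phys. 334 (2015).

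\bibitem{Ha} M. Hayashi, \emph{Universal coding for classical-quantum channel}, Comm. Math. Phys. 289 (2009).

\bibitem{LX} K. Li and Q. Xu, \emph{Completely bounded quasi-norms, their multiplicativity, and new additivity results of quantum channels}, arXiv:2603.16722.

\bibitem{LL} X. Li and Y. Li, \emph{Multiplicative semidefinite programming upper bounds on quantum no-signalling-assisted zero-error capacity}, arXiv:2610.21071.

\bibitem{Mo} C. Mochon, \emph{Quantum weak coin flipping with arbitrarily small bias}, arXiv:0711.4114.

\bibitem{Sh} C. E. Shannon, \emph{The zero error capacity of a noisy channel}, IRE Trans. Inform. Theory 2 (1956).

\bibitem{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).

\bibitem{Wa} J. Watrous, \emph{The theory of quantum information}, Cambridge University Press, 2018.

\end{thebibliography}

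\end{document}
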